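\documentclass[11pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{palatino}
\usepackage{enumitem}
\usepackage{thmtools,thm-restate}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\declaretheorem[numberwithin=section]{theorem}
\declaretheorem[sibling=theorem]{lemma}
\declaretheorem[sibling=theorem]{claim}
\declaretheorem[sibling=theorem]{fact}
\declaretheorem[sibling=theorem]{conjecture}
\declaretheorem[sibling=theorem,style=definition]{definition}

\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pin}{pin}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\gap}{gap}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\title{Rapid Mixing on the\\ Non-Broken Bases of Matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

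\begin{document}
\maketitle

\begin{abstract}
Fix a total ordering of the elements of a matroid. A basis is non-broken (NBC) if it includes no set obtained from a circuit by deleting its least element. We prove that for every matroid of rank $r$ on $n$ elements, and every ordering, the down-up walk on the NBC bases has spectral gap at least $1/(4nr^2)$. This settles a conjecture recorded by Abdolazimi, Lindberg and Oveis Gharan, who had shown that the same walk can be very slow inside a link of the broken circuit complex.

As a consequence we obtain an FPRAS for the absolute value of each coefficient of the characteristic polynomial of a matroid, for the number of acyclic orientations of a graph, for the number of regions of a central hyperplane arrangement, and for the Tutte polynomial in the strip $x\ge1$, $0\le y<1$. We also sharpen the lower bounds for links: already in graphic matroids with $N$ elements, a link can have spectral gap $2^{-\Omega(N)}$, and its size is NP-hard to approximate within a factor $2^{\Omega(N)}$.
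\end{abstract}

\section{Introduction}

A matroid $M=(E,\mathcal I)$ is a finite set $E$ with a nonempty family $\mathcal I$ of \emph{independent} subsets. The family is closed under taking subsets, and a smaller member can always be enlarged by some element of a larger one. The maximal independent sets are the \emph{bases}, their common size $r$ is the \emph{rank}, and the minimal dependent sets are the \emph{circuits}. Anari, Liu, Oveis Gharan and Vinzant \cite{ALOV} proved that a simple exchange chain, the down-up walk, samples the bases of any matroid in polynomial time.

Many classical counting problems concern a subfamily of the bases. Identify $E$ with $[n]=\{1,\dots,n\}$, ordered as usual; since the labelling is arbitrary, this covers every total ordering. A \emph{broken circuit} is a set $C\setminus\{\min C\}$ with $C$ a circuit. A set is \emph{NBC} if it includes no broken circuit. Such a set is independent. Let $n_k$ be the number of NBC sets of size $k$. These numbers do not depend on the ordering.

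\begin{fact}\label{fact:counts}
The numbers $n_k$ have the following interpretations.
\begin{itemize}[itemsep=1pt]
\item They are the absolute values of the coefficients of the characteristic polynomial of $M$, and the Tutte polynomial satisfies $T_M(x,0)=\sum_k n_k(x-1)^{r-k}$ (see \cite{Bjo92,BO92}).
\item For the matroid of a graph, $\sum_k n_k$ counts acyclic orientations \cite{Sta73}. If the graph is connected, $n_r$ counts acyclic orientations with a prescribed unique source \cite{GZ83}, or equivalently maximal parking functions \cite{BCT10}.
\item For the matroid of nonzero vectors in $\R^d$, $\sum_k n_k$ counts the regions into which their orthogonal hyperplanes divide $\R^d$ \cite{Zas75}.
\end{itemize}
\end{fact}

Given positive weights $\lambda_1,\dots,\lambda_n$, put $w(S)=\prod_{e\in S}\lambda_e$. The \emph{down-up walk} on NBC bases repeats two steps:
\begin{enumerate}[itemsep=1pt]
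\item Discard a uniformly random element of the current basis.
\item Move to an NBC basis $B$ that includes the remaining $r-1$ elements, chosen with probability proportional to $w(B)$.
\end{enumerate}
Its stationary distribution is proportional to $w$. When no weights are mentioned, they all equal $1$. The following conjecture arose after \cite{ALOV} and is stated by Abdolazimi, Lindberg and Oveis Gharan \cite{ALO23}.

\begin{conjecture}\label{conj:main}
The mixing time of the down-up walk on NBC bases is bounded by a polynomial in $n$, uniformly over all matroids and orderings.
\end{conjecture}

\subsection{Background}

{\bf Links.} The NBC sets form a pure simplicial complex, the \emph{broken circuit complex}. For an NBC set $\tau$, the facets of the \emph{link} of $\tau$ correspond to the NBC bases that include $\tau$. The walk on the link is the down-up walk that never discards an element of $\tau$. The analysis of ordinary bases in \cite{ALOV} shows that every link is a good spectral expander and then applies a local-to-global theorem.

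The main result of \cite{ALO23} is that this route is closed for NBC bases. Its authors construct truncated graphic matroids with $N=\Theta(p^4)$ elements in which the walk on a link has spectral gap $p^{-\Omega(p)}$. They also prove that, unless $\mathrm{NP}=\mathrm{RP}$, there is no fully polynomial randomized approximation scheme (FPRAS) for the number of NBC bases that include a given set, or for $\sum_B w(B)$ with general weights. They present these results as evidence against Conjecture~\ref{conj:main}, which they leave open.

\medskip\noindent
{\bf Related algorithms.} Bordewich \cite{Bor04} approximated the number of acyclic orientations for a class of sparse graphs. Leake, Lindberg and Oveis Gharan \cite{LLO25} proposed a weighted walk on maximal flags of flats whose partition function is $n_r$, and asked whether it mixes rapidly. Recently an FPRAS for the common bases of two matroids was given in \cite{OAI26} and by Chen and Liu \cite{CL26}. The latter paper deduces an FPRAS for the strong orientations of a graph, which are counted by $\sum_k n_k$ for the cographic matroid. To our knowledge, no FPRAS was known for the NBC bases of a general matroid or for the acyclic orientations of a general graph.

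\medskip\noindent
{\bf The Bochner method.} If a positive semidefinite operator $L$ satisfies $\langle Lf,Lf\rangle\ge\langle f,Lf\rangle$ for all $f$, then its nonzero eigenvalues are at least $1$. This way of bounding a spectral gap is classical for diffusions \cite{BE85}. It was adapted to discrete chains in \cite{BCDP06}, and it is also the main tool of \cite{CL26}. Verifying such an inequality by summing over faces of codimension two goes back to Garland \cite{Gar73}.

\subsection{Our results}

Our main result is that Conjecture~\ref{conj:main} is true, and that it remains true for all weights that do not increase along the ordering. A matroid with a loop has no NBC sets, so we assume that there are no loops.

\begin{restatable}{theorem}{THMmain}\label{thm:main}
Let $M$ be a loopless matroid of rank $r\ge1$ on $[n]$, and let $\lambda_1\ge\dots\ge\lambda_n>0$. The down-up walk on the NBC bases of $M$ has spectral gap at least
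\[
\frac{1}{4nr^2}.
\]
Started at the lexicographically first basis, it is within total variation distance $\eps$ of stationarity after $\lceil 4nr^2(r\ln n+\ln(1/\eps))\rceil$ steps. For equal weights this holds from every starting state.
\end{restatable}

Some hypothesis on the weights is needed: in the hard weighted instances of \cite{ALO23}, the weights are monotone in the opposite direction.

Counting NBC bases only requires conditioning on the largest element, which amounts to passing to a minor. The hardness of general conditioning is therefore no obstacle to the next two results. In both, the matroid is given by an independence oracle.

\begin{restatable}{theorem}{THMcount}\label{thm:count}
There is an FPRAS for $\sum_{B\text{ NBC basis}}w(B)$, for rational weights $\lambda_1\ge\dots\ge\lambda_n>0$, and there is an FPRAS for each $n_k$. In particular, there is an FPRAS for the number of acyclic orientations of a graph, the number of maximal parking functions of a connected graph, and the number of regions of a central arrangement of rational hyperplanes.
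\end{restatable}

\begin{restatable}{theorem}{THMtutte}\label{thm:tutte}
For all fixed rationals $x\ge1$ and $0\le y<1$, there is an FPRAS for $T_M(x,y)$ and for $T_M(y,x)$.
\end{restatable}

We also strengthen the two lower bounds for links in \cite{ALO23}. A variant of their gadget needs no truncation and gives exponents linear in the number of elements. Thus the walk on the whole complex is always fast, while the walk on a link can be exponentially slow.

\begin{restatable}{theorem}{THMlinks}\label{thm:links}
There is a constant $c>0$ with the following properties.
\begin{enumerate}[label=(\alph*),itemsep=1pt]
\item For infinitely many $N$, there are a simple graph with $N$ ordered edges and an NBC set $\tau$ such that the walk on the link of $\tau$ has spectral gap at most $2^{-cN}$.
\item Unless $\mathrm{NP}=\mathrm{RP}$, no randomized polynomial-time algorithm approximates, within a factor $2^{cN}$, the number of NBC spanning trees that include a given edge set in a simple graph with $N$ ordered edges.
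\end{enumerate}
\end{restatable}

\noindent{\bf Proof idea.} We apply the Bochner method to an auxiliary operator. For an NBC set $I$ of size $r-1$, the bases that include $I$ are the leaves of a tree whose vertices are chains of flats. We turn this tree into an electrical network, with resistances given by the increments of $1/\lambda_k$, and let $L$ be the weighted sum of the effective Laplacians of these networks. In the comparison of $\langle Lf,Lf\rangle$ with $\langle f,Lf\rangle$, each branch point of the tree produces an error term labelled by an element $b\in I$. This term is paid for by a two-dimensional network attached to $I\setminus\{b\}$. Inside the link of a set containing $b$ that network is unavailable, which is why the argument does not apply to links.

The construction was guided by geometry. Our chains of flats are lattice points of the Bergman fan \cite{AK06}, and Lemma~\ref{lem:poincare} is modelled on the Brascamp--Lieb inequality \cite{BL76}. The form in Lemma~\ref{lem:form} was suggested by the Hodge index theorem for matroids \cite{AHK18}, by normal complexes \cite{NR21}, and by the Bochner approach to mixed volumes \cite{SvH19}. The proof uses none of these results.

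\section{Preliminaries}

We write $S+e$ for $S\cup\{e\}$, and only when $e\notin S$. We also write $S-e=S\setminus\{e\}$ and $S_{>k}=\{e\in S:e>k\}$, and define $S_{\ge k}$ likewise. The rank and closure functions are $\rk$ and $\cl$, and a \emph{flat} is a closed set. For flats, $A\lessdot A'$ means that $A\subset A'$ and $\rk A'=\rk A+1$, and $A\vee A'=\cl(A\cup A')$. If $P\subset R$ are flats whose ranks differ by two, then at least two flats lie strictly between them, and every element of $R\setminus P$ belongs to exactly one of these.

The next lemma is standard (see \cite{Bjo92}).

\begin{lemma}\label{lem:nbc}
Let $M$ be a loopless matroid of rank $r\ge1$ on $[n]$.
\begin{enumerate}[label=(\roman*),itemsep=1pt]
\item A set $S$ is NBC if and only if $k\notin\cl(S_{>k})$ for all $k\in[n]$. In particular, every NBC basis contains $1$.
\item If $I$ is NBC, $|I|<r$ and $e=\min([n]\setminus\cl I)$, then $I+e$ is NBC. Hence every NBC set extends to an NBC basis.
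\item The lexicographically first basis $B_0$ is NBC, and every NBC basis is connected to it by single exchanges through NBC bases.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We have $k\in\cl(S_{>k})$ exactly when some circuit $C$ has $\min C=k$ and $C-k\subseteq S$.

(ii) Suppose that $k\in\cl((I+e)_{>k})$. Since $k\notin\cl(I_{>k})$, we get $e>k$ and, by exchange, $e\in\cl(I_{>k}+k)$. But $k<e$ implies $k\in\cl I$, so $e\in\cl I$, a contradiction.

(iii) Let $B$ be an NBC basis. If some $b\in B$ is larger than $\min([n]\setminus\cl(B-b))$, then (ii) gives an exchange that lowers the sum of the elements. Otherwise no $b\in B$ is spanned by $\{1,\dots,b-1\}$, so the greedy algorithm selects all of $B$, and $B=B_0$.
\end{proof}

For functions on the NBC bases, put
\[
\langle f,g\rangle=\sum_B w(B)f(B)g(B),\qquad \Var_w(f)=\min_{a\in\R}\sum_B w(B)(f(B)-a)^2 .
\]
Let $P^\vee$ be the transition matrix of the down-up walk. For an NBC set $I$ of size $r-1$, let $\bar f_I$ be the $w$-weighted mean of $f$ over the NBC bases that include $I$. Then $\langle f,P^\vee f\rangle=\frac1r\sum_I\sum_{B\supset I}w(B)\bar f_I^{\,2}$. So $P^\vee$ is positive semidefinite, and
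\begin{equation}\label{eq:dirichlet}
\langle f,f-P^\vee f\rangle=\frac1r\sum_I\sum_{B\supset I}w(B)\bigl(f(B)-\bar f_I\bigr)^2 .
\end{equation}
The spectral gap is the minimum of $\langle f,f-P^\vee f\rangle/\Var_w(f)$ over nonconstant $f$. We take it to be $1$ if there is only one state.

\begin{fact}[see \cite{LP17}]\label{fact:markov}
Let $P$ be a reversible chain on $\Omega$ with stationary distribution $\pi$.
\begin{enumerate}[label=(\roman*),itemsep=1pt]
\item If $P$ is positive semidefinite, then the chain started at $B$ is within total variation distance $\eps$ of $\pi$ at all times $t\ge\gap(P)^{-1}\ln(1/(\eps\pi(B)))$.
\item If $\pi$ is uniform and $0<|S|\le|\Omega|/2$, then $\gap(P)\le2|\partial S|/|S|$, where $\partial S$ is the set of states of $S$ from which $S$ can be left in one step.
\end{enumerate}
\end{fact}

\begin{fact}[Dirichlet problem]\label{fact:harmonic}
Let $U$ be a set of vertices of a finite graph, and suppose that every vertex of $U$ has a path to a vertex outside $U$. Let $a(u,v)>0$ be given for all $u\in U$ and all neighbors $v$ of $u$. Then every function $f$ on the complement of $U$ has a unique extension with $\sum_{v\sim u}a(u,v)(f(v)-f(u))=0$ for all $u\in U$, and the extension is linear in $f$. If $a$ comes from symmetric edge weights, this extension minimizes $\sum_{uv}a(u,v)(f(u)-f(v))^2$ among all extensions.
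\end{fact}

Indeed, the linear system is square, and by the maximum principle its homogeneous version has only the zero solution. Finally, we need three properties of one quadratic form.

\begin{lemma}\label{lem:form}
For $m\ge2$ and $x,y\in\R^m$, write $X=\sum_ix_i$ and $Y=\sum_iy_i$, and define
\[
\Psi(x,y)=X^2+\frac{Y^2}{m-1}-\sum_{i=1}^m(x_i-y_i)^2 .
\]
\begin{enumerate}[label=(\roman*),itemsep=1pt]
\item If $x_i-y_i$ does not depend on $i$, then $\Psi(x,y)\ge0$.
\item If $(m-1)X+Y=0$, then $\Psi(x,y)\le0$.
\item If $x_1=0$ and $y_1=-X$, then $\Psi(x,y)\le0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each part follows from the Cauchy--Schwarz inequality. In (i),
\[
\sum_i(x_i-y_i)^2=\frac{(X-Y)^2}{m}\le X^2+\frac{Y^2}{m-1}.
\]
In (ii),
\[
\sum_i(x_i-y_i)^2\ge\frac{(X-Y)^2}{m}=mX^2=X^2+\frac{Y^2}{m-1}.
\]
In (iii), $(x_1-y_1)^2=X^2$ and $\sum_{i\ge2}(y_i-x_i)=Y$, so $\sum_{i\ge2}(x_i-y_i)^2\ge Y^2/(m-1)$.
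\end{proof}

\section{Results}

We first dispose of the lower bounds, which are independent of the rest of the paper. Part (a) uses the familiar bottleneck for independent sets in bipartite expanders \cite{DFJ02}. Part (b) uses the following consequence of the PCP theorem, in which $\alpha(G)$ is the independence number.

\begin{theorem}[\cite{PY91,ALMSS98}]\label{thm:pcp}
There are constants $\Delta$ and $0<a<b$ such that, for graphs $G=(V,E)$ of maximum degree at most $\Delta$, it is NP-hard to distinguish $\alpha(G)\le a|V|$ from $\alpha(G)\ge b|V|$.
\end{theorem}

\THMlinks*
\begin{proof}
Let $G=(V,E)$ be a simple graph and let $\ell\ge1$. Following \cite{ALO23}, add a vertex $z$, and for all $v\in V$ and $i\in[\ell]$ add a vertex $z_{v,i}$ with edges $e_{v,i}=zz_{v,i}$ and $f_{v,i}=z_{v,i}v$. The new graph is simple and connected and has $N=|E|+2\ell|V|$ edges. Order them so that $E$ comes first, then the edges $e_{v,i}$, and then the edges $f_{v,i}$. Let $\tau$ be the set of all $e_{v,i}$, and let $\Omega$ be the set of NBC spanning trees that include $\tau$. For $T\in\Omega$, let $R(T)=\{v:f_{v,i}\in T\text{ for some }i\}$.

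\begin{claim}\label{claim:gadget}
Every $R(T)$ is an independent set of $G$. For each independent set $R$ of $G$, at most $2^{|E|}\ell^{|R|}$ trees in $\Omega$ have $R(T)=R$, and at least $\ell^{|R|}$ have $R(T)\supseteq R$.
\end{claim}

A tree $T\in\Omega$ has at most one edge $f_{v,i}$ for each $v$, because it is acyclic. This gives the upper bound. If $uv\in E$, then $\{f_{u,i},e_{u,i},e_{v,j},f_{v,j}\}$ is a broken circuit, so $R(T)$ is independent.

For the lower bound, choose $i_v\in[\ell]$ for each $v\in R$, and let $S=\tau\cup\{f_{v,i_v}:v\in R\}$. Suppose that $C-\min C\subseteq S$ for a cycle $C$. If $C$ meets $E$, then its only edge in $E$ is $\min C=uv$, which forces $u,v\in R$. Otherwise $C$ is a four-cycle $z,z_{v,i},v,z_{v,j}$, which forces $f_{v,i},f_{v,j}\in S$. Both are impossible, so $S$ is NBC. By Lemma~\ref{lem:nbc}(ii), $S$ extends to a tree in $\Omega$, and different choices of the $i_v$ give different trees. The claim follows.

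(a) Take two sets $V_1,V_2$ of $p$ vertices and choose $22p$ edges between them, independently and uniformly, discarding repetitions. Since $4^p(15/16)^{22p}<1$, some outcome $G$ has an edge between every two subsets of $V_1$ and $V_2$ of size at least $p/4$. So every independent set has fewer than $p/4$ vertices on one of the two sides.

Let $D(T)=|R(T)\cap V_1|-|R(T)\cap V_2|$. Claim~\ref{claim:gadget}, applied to $R=V_1$ and $R=V_2$, shows that each of $\{D>0\}$ and $\{D<0\}$ contains at least $\ell^p$ trees. One of them, say $\Omega_+=\{D>0\}$, contains at most half of $\Omega$. A step changes $D$ by at most $2$, so every $T\in\partial\Omega_+$ has $D(T)\in\{1,2\}$ and hence $|R(T)|\le p/2+2$. Therefore $|\partial\Omega_+|\le2^{2p}2^{22p}\ell^{p/2+2}$. For $\ell=2^{50}$, Fact~\ref{fact:markov}(ii) bounds the gap by $2^{101-p}$, and $N=\Theta(p)$.

(b) The claim gives $\ell^{\alpha(G)}\le|\Omega|\le2^{|V|+|E|}\ell^{\alpha(G)}$. Choose a constant $\ell$ with $\ell^{b-a}\ge2^{\Delta+2}$. The resulting bounds on $|\Omega|$ in the two cases of Theorem~\ref{thm:pcp} are then separated by a factor of at least $2^{|V|}$, while $N\le(\Delta+2\ell)|V|$. For small $c$, an approximation within $2^{cN}$ distinguishes the cases. This gives $\mathrm{NP}\subseteq\mathrm{BPP}$, and hence $\mathrm{NP}=\mathrm{RP}$.
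\end{proof}

We turn to Theorem~\ref{thm:main}. Let $M$ be loopless of rank $r\ge2$. Let $\cN_d$ be the family of NBC sets of size $d$ that contain $1$, so that $\cN_r$ is the set of all NBC bases. Until the end of Lemma~\ref{lem:poincare} we assume that the weights are \emph{strictly} decreasing, and we put
\[
s_k=\frac1{\lambda_k}\quad(1\le k\le n),\qquad c_k=\frac1{s_k-s_{k-1}}>0\quad(2\le k\le n).
\]

\medskip\noindent{\bf Chains of flats.}

\begin{definition}
A \emph{chain} is a sequence $F=(F_1,\dots,F_{n+1})$ of flats such that
\[
[n]=F_1\supseteq F_2\supseteq\dots\supseteq F_{n+1}=\emptyset\qquad\text{and}\qquad F_k\subseteq\{k,\dots,n\}\ \text{ for all }k.
\]
Its set of \emph{pins} is $\pin(F)=\{k\in[n]:k\in F_k\}$.
\end{definition}

We have $1\in\pin(F)$ and $\cl(\pin(F)_{>k})\subseteq F_{k+1}\not\ni k$, so $\pin(F)$ is NBC. Conversely, every $S\in\cN_d$ is the set of pins of the chain $F^S$ given by $F^S_k=\cl(S_{\ge k})$ for $k\ge2$; this follows from Lemma~\ref{lem:nbc}(i). The rank drops between $F_k$ and $F_{k+1}$ at every pin $k$. So if $\pin(F)$ is a basis $B$, then $\rk F_k=|B_{\ge k}|$ for all $k$, and $F=F^B$. We identify $B$ with $F^B$.

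\begin{definition}
For $J\in\cN_d$, the vertices of the graph $\Gamma_J$ are the chains $F$ with $J\subseteq\pin(F)$. Two vertices $F,F'$ are joined by an edge of \emph{index} $k$ if they agree outside position $k$ and $F_k\lessdot F'_k$ or $F'_k\lessdot F_k$. Necessarily $2\le k\le n$.
\end{definition}

For a vertex $F$ of $\Gamma_J$ and $k\in[n]$, define a flat $K_k\subseteq F_k$ and the \emph{slack} at level $k$ by
\[
K_k=\begin{cases}F_{k+1}&\text{if }k\notin J,\\ \cl(F_{k+1}+k)&\text{if }k\in J,\end{cases}
\qquad\qquad \sigma_k=\rk F_k-\rk K_k\ge0 .
\]
Then $\sum_k\sigma_k=r-|J|$, and $\sigma_k\ge1$ for every $k\in\pin(F)\setminus J$. The edges at $F$ are exactly the following \emph{moves}.
\begin{itemize}[itemsep=1pt]
\item An \emph{up-move of level $k$} replaces $F_{k+1}$ by a flat $A$ with $F_{k+1}\lessdot A\subseteq F_k$ and $k\notin A$.
\item A \emph{down-move of level $k\ge2$} replaces $F_k$ by a flat $H$ with $K_k\subseteq H\lessdot F_k$.
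\end{itemize}
We name a move by its flat $A$ or $H$. An up-move of level $k$ has index $k+1$ and transfers a unit of slack to level $k+1$. A down-move of level $k$ has index $k$ and transfers a unit of slack to level $k-1$. We will use three further observations.
\begin{enumerate}[label=(M\arabic*),itemsep=1pt]
\item\label{m:slack} For an up-move $A$ of level $k$, the flat $\hat A=A\vee K_k$ satisfies $K_k\lessdot\hat A\subseteq F_k$, because $k\notin A$. So moves of level $k$, in either direction, exist only if $\sigma_k\ge1$.
\item\label{m:exists} If $\sigma_k\ge1$ and $k\notin\pin(F)\setminus J$, then there is an up-move of level $k$. Indeed, take $A=\cl(F_{k+1}+e)$ with $e\in F_k\setminus K_k$. If $k\notin F_k$, then clearly $k\notin A$. If $k\in J$, then $k\in A$ would give $A=K_k$, which does not contain $e$.
\item\label{m:same} The moves of level $k$ at $F$ depend on $J$ only through whether $k\in J$.
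\end{enumerate}

\medskip\noindent{\bf Codimension one.}
Let $I\in\cN_{r-1}$. A vertex $F$ of $\Gamma_I$ has slack $1$ at exactly one level, which we call its \emph{height} $t(F)$. An edge of index $k$ joins vertices of heights $k-1$ and $k$.

\begin{claim}\label{claim:tree}
The graph $\Gamma_I$ is a tree with root $F^I$, and the root is its only vertex of height $1$. Its leaves, meaning its vertices without children, are the NBC bases $I+v$, and $t(I+v)=v$. Every other vertex has $\pin(F)=I$, and has exactly one child if $t(F)\notin I$.
\end{claim}
\begin{proof}
If $t(F)=1$, then $\rk F_k=|I_{\ge k}|$ for all $k\ge2$, so $F=F^I$. If $t=t(F)\ge2$, then $F$ has exactly one down-move, namely $K_t$. Thus $\Gamma_I$ is a tree rooted at $F^I$, and the children of $F$ are its up-moves.

We have $\pin(F)\setminus I\subseteq\{t\}$. If $t\in\pin(F)\setminus I$, then $F$ is the basis $I+t$. The only candidate for an up-move is then $F_t$, which contains $t$, so $F$ is a leaf. Otherwise $\pin(F)=I$, and $F$ has a child by \ref{m:exists}. If moreover $t\notin I$, then $F_{t+1}\lessdot F_t$, so this child is unique. Finally, every NBC basis $I+v$ is a vertex of $\Gamma_I$ with slack at level $v$.
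\end{proof}

Fix $f:\cN_r\to\R$. For an edge $FF'$ of index $k$, write
\[
\xi(F,F')=c_k\bigl(f(F')-f(F)\bigr)
\]
whenever both values are defined. A chain with $r-1$ pins is a non-leaf vertex of exactly one tree, namely $\Gamma_{\pin(F)}$. By Fact~\ref{fact:harmonic} we can extend $f$ to all these chains so that
\begin{equation}\label{eq:harmonic}
\sum_{F'\sim F\text{ in }\Gamma_I}\xi(F,F')=0\qquad\text{for every $I\in\cN_{r-1}$ and every non-leaf vertex $F$ of $\Gamma_I$.}
\end{equation}
The \emph{current} into a vertex $F$ of $\Gamma_I$ is $\phi_I(F)=\xi(\mathrm{parent}(F),F)$, and it is $0$ at the root. By \eqref{eq:harmonic}, the current into a non-leaf vertex is the sum of the currents into its children. Define
\[
\cE_I(f)=\sum_{k=2}^n\ \sum_{\substack{FF'\text{ edge of }\Gamma_I\\ \text{of index }k}}c_k\bigl(f(F)-f(F')\bigr)^2,
\qquad
\delta_I(F)=\phi_I(F)^2-\sum_{F'\text{ child of }F}\phi_I(F')^2,
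\]
and let $\beta(I,b)$ be the sum of $\delta_I(F)$ over the vertices of height $b$. Grouping terms by vertices gives
\[
\cE_I(f)=\sum_{F\ne F^I}\bigl(s_{t(F)}-s_{t(F)-1}\bigr)\phi_I(F)^2=\sum_Fs_{t(F)}\,\delta_I(F).
\]
Here $\delta_I(F)\le0$ at the root, $\delta_I(F)=0$ at a vertex with one child, and $\delta_I(F)=\phi_I(F)^2$ at a leaf. By Claim~\ref{claim:tree},
\begin{equation}\label{eq:energy}
\cE_I(f)\le\sum_{v:\,I+v\in\cN_r}s_v\,\phi_I(I+v)^2+\sum_{b\in I-1}s_b\,\beta(I,b).
\end{equation}

\medskip\noindent{\bf Codimension two.}
The next lemma controls the last sum in \eqref{eq:energy}. It is the heart of the proof.

\begin{lemma}\label{lem:local}
Let $r\ge3$ and $J\in\cN_{r-2}$. Then
\[
\sum_{b:\,J+b\in\cN_{r-1}}\beta(J+b,b)\ \le\sum_{\substack{u<v:\\ B=J+u+v\in\cN_r}}2\,\phi_{J+u}(B)\,\phi_{J+v}(B).
\]
\end{lemma}
\begin{proof}
We work in $\Gamma_J$, which contains every tree $\Gamma_{J+b}$ as an induced subgraph. The total slack of a vertex is $2$. Call a vertex \emph{split} if two levels have slack $1$, and \emph{double} if one level $k$ has slack $2$. At a double vertex, let $H_1,\dots,H_m$ be the flats strictly between $K_k$ and $F_k$, so that $m\ge2$. For a move from $F$ to $F'$, we refer to $\xi(F,F')$ as the \emph{value} of the move.

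\smallskip\noindent\emph{Step 1: extending $f$.}
So far $f$ is defined at all vertices except those with $\pin(F)=J$. At these vertices we impose the equations
\begin{align}
\sum_{\text{all moves}}\xi(F,F')&=0&&\text{if $F$ is split},\label{eq:split}\\
(m-1)\sum_{\text{up-moves}}\xi(F,F')+\sum_{\text{down-moves}}\xi(F,F')&=0&&\text{if $F$ is double}.\label{eq:double}
\end{align}
Every such vertex has an up-move by \ref{m:exists}, and up-moves increase $\sum_k\rk F_k$. So from each of them we can reach a vertex with $\pin(F)\ne J$. By Fact~\ref{fact:harmonic}, the equations have a solution.

\smallskip\noindent\emph{Step 2: a nonnegative sum.}
We consider two kinds of subgraphs of $\Gamma_J$, called \emph{cells}.
\begin{itemize}[itemsep=1pt]
\item A \emph{square} consists of four vertices that agree outside two positions $p\ne p'$, where $(F_p,F_{p'})$ ranges over $\{A,A'\}\times\{C,C'\}$ for some flats $A\lessdot A'$ and $C\lessdot C'$.
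\item A \emph{diamond} is determined by two vertices that agree outside one position $p$, where they have flats $P\subset R$ with $\rk R=\rk P+2$. These are its \emph{bottom} and its \emph{top}. Placing any flat strictly between $P$ and $R$ in position $p$ gives another vertex of $\Gamma_J$. All these \emph{middle} vertices belong to the diamond.
\end{itemize}
Let $F$ be a vertex of a cell $Z$, and let $\xi_1,\dots,\xi_d$ be the values of the moves at $F$ that stay in $Z$. Put
\[
q_Z(F)=\begin{cases}
\dfrac{1}{d-1}\Bigl(\sum_i\xi_i\Bigr)^2-\sum_i\xi_i^2&\text{if $F$ is the top of a diamond},\\[2ex]
\Bigl(\sum_i\xi_i\Bigr)^2-\sum_i\xi_i^2&\text{otherwise}.
\end{cases}
\]
At a vertex of a square, and at a middle vertex of a diamond, this equals $2\xi_1\xi_2$.

For a square on which $f$ takes the values $f_{00},f_{10},f_{01},f_{11}$, expanding gives
\[
\sum_{F\in Z}q_Z(F)=2c_pc_{p'}(f_{00}-f_{10}-f_{01}+f_{11})^2\ge0 .
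\]
For a diamond, let $x_i$ and $y_i$ be the values of the moves from the bottom and from the top to the $i$-th middle vertex. That vertex contributes $2x_iy_i$, so $\sum_{F\in Z}q_Z(F)=\Psi(x,y)$. The difference $x_i-y_i=c_p(f(\text{top})-f(\text{bottom}))$ does not depend on $i$, so this sum is nonnegative by Lemma~\ref{lem:form}(i). With $Q(F)=\sum_{Z\ni F}q_Z(F)$, we conclude that
\begin{equation}\label{eq:Qsum}
\sum_{F}Q(F)\ge0 .
\end{equation}

\smallskip\noindent\emph{Step 3: the cells through a vertex.}
The cells that contain $F$ are the following, each listed once:
\begin{enumerate}[label=(C\arabic*),itemsep=1pt]
\item\label{c:diff} for each pair of moves of different levels, a square or a diamond with $F$ in the middle;
\item\label{c:updown} for each up-move $A$ and down-move $H$ of the same level with $A\subseteq H$, a square;
\item\label{c:upup} for each $k$ and each flat $R$ with $F_{k+1}\subset R\subseteq F_k$, $\rk R=\rk F_{k+1}+2$ and $k\notin R$, a diamond with bottom $F$;
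\item\label{c:downdown} for each $k\ge2$ and each flat $P$ with $K_k\subseteq P\subset F_k$ and $\rk P=\rk F_k-2$, a diamond with top $F$.
\end{enumerate}
To see this, note that two moves of different indices span a square exactly when performing both gives a vertex. The only condition that can fail is the inclusion between consecutive positions $k$ and $k+1$. It can fail only if $F_k$ is lowered to some $H$ and $F_{k+1}$ is raised to some $A$. These are two moves of level $k$, and the inclusion reads $A\subseteq H$. Two moves of the same index and of opposite directions have different levels, and they determine a diamond with $F$ in the middle. Two moves of the same index and the same direction have the same level. This accounts for \ref{c:diff} and \ref{c:updown}. Items \ref{c:upup} and \ref{c:downdown} restate the definition of a diamond.

Each of \ref{c:updown}, \ref{c:upup} and \ref{c:downdown} requires slack $2$ at the level $k$ in question. In \ref{c:updown} we have $K_k\lessdot\hat A\subseteq H\lessdot F_k$. In \ref{c:upup} we have $\rk(R\vee K_k)=\rk K_k+2$, because $k\notin R$. In \ref{c:downdown} it is immediate.

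\smallskip\noindent\emph{Step 4: split vertices.}
Suppose that $F$ has slack at the levels $u\ne v$. Let $X_u$ and $X_v$ be the sums of the values of the moves of these two levels. Only \ref{c:diff} occurs, so $Q(F)=2X_uX_v$. Since $\pin(F)\setminus J\subseteq\{u,v\}$, there are three cases, up to exchanging $u$ and $v$.
\begin{itemize}[itemsep=1pt]
\item If $\pin(F)=J$, then $X_u+X_v=0$ by \eqref{eq:split}, so $Q(F)\le0$.
\item If $\pin(F)=J+v$, then $F$ is a non-leaf vertex of $\Gamma_{J+v}$ of height $u$. By \ref{m:same}, its edges in that tree are exactly the moves of level $u$. So $X_u=0$ by \eqref{eq:harmonic}, and $Q(F)=0$.
\item If $\pin(F)=J+u+v=B$, then $F$ is a leaf of both $\Gamma_{J+v}$ and $\Gamma_{J+u}$. By \ref{m:same}, $X_u=-\phi_{J+v}(B)$ and $X_v=-\phi_{J+u}(B)$. So $Q(F)=2\phi_{J+u}(B)\phi_{J+v}(B)$.
\end{itemize}
Every NBC basis that includes $J$ occurs in the last case.

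\smallskip\noindent\emph{Step 5: double vertices.}
Suppose that $F$ has slack $2$ at level $k$. If $k\ge2$, the down-moves are $H_1,\dots,H_m$, and we let $y_i$ be the value of $H_i$. If $k=1$, there are no down-moves, and we put $y_i=0$. Let $x_i$ be the sum of the values of the up-moves $A$ with $\hat A=H_i$, or equivalently with $A\subseteq H_i$. Write $X=\sum_ix_i$ and $Y=\sum_iy_i$.

No cell of type \ref{c:diff} occurs. The cells \ref{c:updown} contribute $2\sum_ix_iy_i$ to $Q(F)$. In \ref{c:downdown} we must have $P=K_k$, and the contribution is $Y^2/(m-1)-\sum_iy_i^2$. The cells \ref{c:upup} contribute the sum of the products of the values of $A$ and $A'$, over all ordered pairs of distinct up-moves with $k\notin A\vee A'$. Call this sum $W$. Then
\begin{equation}\label{eq:Qdouble}
Q(F)=\Psi(x,y)+W-\Bigl(X^2-\sum_ix_i^2\Bigr).
\end{equation}
There are again three cases.
\begin{itemize}[itemsep=2pt]
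\item Suppose that $k\notin F_k$. Then $\pin(F)=J$, the up-moves are $H_1,\dots,H_m$, and every pair of them is counted in $W$. So $W=X^2-\sum_ix_i^2$. By \eqref{eq:double} and Lemma~\ref{lem:form}(ii), $Q(F)=\Psi(x,y)\le0$.

\item Suppose that $k\in J$. Again $\pin(F)=J$. For distinct up-moves $A$ and $A'$, the flats $A\vee A'$, $\hat A$ and $\hat A'$ all have rank $\rk F_{k+1}+2$. Hence $k\in A\vee A'$ if and only if $\hat A=\hat A'$. So $W=\sum_{i\ne j}x_ix_j=X^2-\sum_ix_i^2$, and $Q(F)\le0$ as in the previous case.

\item Suppose that $k\in F_k\setminus J$. Then $\pin(F)=J+k$ and $K_k=F_{k+1}$. Exactly one $H_i$ contains $k$, say $H_1$. The up-moves are $H_2,\dots,H_m$, so $x_1=0$. Any two of them have join $F_k\ni k$, so $W=0$.

In the tree $\Gamma_{J+k}$, the vertex $F$ has height $k\ge2$. Its parent is the down-move $H_1$, and its children are the up-moves $H_2,\dots,H_m$. By \eqref{eq:harmonic}, $\phi_{J+k}(F)=-y_1=X$, and so $\delta_{J+k}(F)=X^2-\sum_ix_i^2$. Now \eqref{eq:Qdouble} and Lemma~\ref{lem:form}(iii) give
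\[
Q(F)=\Psi(x,y)-\delta_{J+k}(F)\le-\delta_{J+k}(F).
\]
\end{itemize}
For each $b\notin J$ with $J+b\in\cN_{r-1}$, every vertex of height $b$ in $\Gamma_{J+b}$ occurs in the last case, with $k=b$. Substituting the bounds of Steps 4 and 5 into \eqref{eq:Qsum} proves the lemma.
\end{proof}

\medskip\noindent{\bf The spectral gap.}
Summing Lemma~\ref{lem:local} over $J$ gives a Poincar\'e inequality.

\begin{lemma}\label{lem:poincare}
Let $\lambda_1>\dots>\lambda_n>0$. For every $f:\cN_r\to\R$ and all real numbers $(a_I)_{I\in\cN_{r-1}}$,
\[
\Var_w(f)\ \le\sum_{I\in\cN_{r-1}}w(I)\,\cE_I(f)\ \le\sum_{I\in\cN_{r-1}}\ \sum_{v:\,I+v\in\cN_r}\frac{w(I+v)}{1-\lambda_v/\lambda_{v-1}}\bigl(f(I+v)-a_I\bigr)^2 .
\]
\end{lemma}
\begin{proof}
Define a linear operator on functions $f:\cN_r\to\R$ by
\[
(Lf)(B)=\sum_{v\in B-1}s_v\,\phi_{B-v}(B),
\]
where the currents are those of $f$. Let $\cE_I(f,g)$ be the symmetric bilinear form associated with $\cE_I$. Summation by parts on $\Gamma_I$, together with \eqref{eq:harmonic}, gives $\cE_I(f,g)=\sum_{B\supset I}g(B)\phi_I(B)$. Since $w(B)s_v=w(B-v)$, it follows that
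\[
\langle Lf,g\rangle=\sum_{I\in\cN_{r-1}}w(I)\,\cE_I(f,g).
\]
So $L$ is self-adjoint and positive semidefinite. If $Lf=0$, then $f$ is constant on each tree, and hence constant on $\cN_r$ by Lemma~\ref{lem:nbc}(iii).

Expand the square $(Lf)(B)^2$, and group the diagonal terms by $I=B-v$ and the cross terms by $J=B-u-v$. This gives
\begin{align*}
\langle Lf,Lf\rangle
&=\sum_{I\in\cN_{r-1}}w(I)\sum_{v}s_v\,\phi_I(I+v)^2+\sum_{J\in\cN_{r-2}}w(J)\sum_{\substack{u<v:\\B=J+u+v\in\cN_r}}2\,\phi_{J+u}(B)\,\phi_{J+v}(B)\\
&\ge\sum_{I\in\cN_{r-1}}w(I)\sum_{v}s_v\,\phi_I(I+v)^2+\sum_{J\in\cN_{r-2}}w(J)\sum_b\beta(J+b,b)\\
&=\sum_{I\in\cN_{r-1}}w(I)\Bigl(\sum_{v}s_v\,\phi_I(I+v)^2+\sum_{b\in I-1}s_b\,\beta(I,b)\Bigr)
\ \ge\ \langle Lf,f\rangle .
\end{align*}
The first inequality is Lemma~\ref{lem:local} and the second is \eqref{eq:energy}. For $r=2$ the sums over $J$ and $b$ are empty. Thus every nonzero eigenvalue of $L$ is at least $1$. The kernel consists of the constants, so $\Var_w(f)\le\langle Lf,f\rangle$. This is the first inequality of the lemma.

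For the second, compare the harmonic extension of $f$ to $\Gamma_I$ with the extension that equals $a_I$ at every non-leaf vertex. By Fact~\ref{fact:harmonic},
\[
\cE_I(f)\le\sum_vc_v\bigl(f(I+v)-a_I\bigr)^2 .
\]
Finally, $w(I)c_v=w(I+v)/(1-\lambda_v/\lambda_{v-1})$.
\end{proof}

A small perturbation removes the assumption of strict monotonicity.

\THMmain*
\begin{proof}
If $r=1$, the only NBC basis is $\{1\}$. Let $r\ge2$. Put $\eta=1/(nr)$ and $\lambda'_k=(1-\eta)^k\lambda_k$, and let $w'$ be the corresponding product weight. Then $1-\lambda'_v/\lambda'_{v-1}\ge\eta$ for all $v\ge2$. The elements of a basis sum to at most $nr$, and $(1-\eta)^{nr}\ge1/4$. So $w(B)/4\le w'(B)\le w(B)$ for every basis $B$.

Apply Lemma~\ref{lem:poincare} to $\lambda'$, taking $a_I$ to be the $w$-weighted mean $\bar f_I$. By \eqref{eq:dirichlet},
\[
\Var_w(f)\le4\Var_{w'}(f)\le4nr\sum_{I\in\cN_{r-1}}\sum_{B\supset I}w(B)\bigl(f(B)-\bar f_I\bigr)^2\le4nr^2\,\langle f,f-P^\vee f\rangle .
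\]
This is the bound on the gap.

The greedy basis $B_0$ has maximum weight among all bases, because the weights do not increase. Its stationary probability is therefore at least $n^{-r}$. For equal weights the same is true of every NBC basis. The mixing time bound now follows from Fact~\ref{fact:markov}(i).
\end{proof}

It remains to pass from sampling to counting, which we do by self-reduction in the manner of \cite{JVV86}.

\THMcount*
\begin{proof}
Write $Z(M)=\sum_Bw(B)$, with the sum over NBC bases. If $M$ has a loop, then $Z(M)$ and all $n_k$ vanish. If $M$ is empty, then $Z(M)=n_0=1$. Assume neither holds. By Lemma~\ref{lem:nbc}(i), a step of the walk takes $O(n^2)$ oracle calls. So Theorem~\ref{thm:main} gives a polynomial-time approximate sampler.

Let $p$ be the stationary probability that $n\in B$. By Lemma~\ref{lem:nbc}(i), a set $B\ni n$ is an NBC basis of $M$ if and only if $B-n$ is an NBC basis of the contraction $M/n$. If $p<1$, then $n$ is not a coloop, and the NBC bases that avoid $n$ are those of the deletion $M\setminus n$. Thus
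\[
Z(M)=\frac{\lambda_n\,Z(M/n)}{p}\quad\text{if }p>0,\qquad\qquad Z(M)=\frac{Z(M\setminus n)}{1-p}\quad\text{if }p<1 .
\]
Let $0<\eps<1$. With polynomially many samples, estimate $p$ to additive error $\eps/(10n)$, with failure probability at most $1/(4n)$. Use an identity whose estimated denominator is at least $1/2$. The true denominator is then at least $2/5$, so its estimate has relative error at most $\eps/(4n)$.

Recurse on the minor, keeping the same error tolerances. The minor is loopless because it has an NBC basis, and its weights still do not increase. After $n$ rounds we obtain $Z(M)$ within a factor $1\pm\eps$, with probability at least $3/4$.

For $1\le k\le r$, let $M_k$ be the truncation of $M$ to rank $k$, whose independent sets are those of $M$ of size at most $k$. Let $t_k$ be its number of NBC bases, and put $t_0=t_{r+1}=0$. A set of size less than $k$ has the same closure in $M_k$ as in $M$. So by Lemma~\ref{lem:nbc}(i), $t_k$ counts the NBC sets of $M$ of size $k$ that contain $1$. By the same criterion, adding or removing $1$ does not affect whether a set is NBC. Hence $n_k=t_k+t_{k+1}$, and we have an FPRAS for each summand. The remaining statements follow from Fact~\ref{fact:counts}.
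\end{proof}

Theorem~\ref{thm:tutte} follows from Theorem~\ref{thm:count} by series and parallel extensions. The details are in Appendix~\ref{app:tutte}.

\begin{thebibliography}{ALMSS98}
\small

\bibitem[ALO23]{ALO23} D.~Abdolazimi, K.~Lindberg and S.~Oveis Gharan. On optimization and counting of non-broken bases of matroids. arXiv:2305.03307, 2023.

\bibitem[AHK18]{AHK18} K.~Adiprasito, J.~Huh and E.~Katz. Hodge theory for combinatorial geometries. \emph{Ann. of Math.} 188 (2018).

\bibitem[ALOV24]{ALOV} N.~Anari, K.~Liu, S.~Oveis Gharan and C.~Vinzant. Log-concave polynomials II: high-dimensional walks and an FPRAS for counting bases of a matroid. \emph{Ann. of Math.} 199 (2024). Preliminary version in STOC 2019.

\bibitem[AK06]{AK06} F.~Ardila and C.~Klivans. The Bergman complex of a matroid and phylogenetic trees. \emph{J. Combin. Theory Ser. B} 96 (2006).

\bibitem[ALMSS98]{ALMSS98} S.~Arora, C.~Lund, R.~Motwani, M.~Sudan and M.~Szegedy. Proof verification and the hardness of approximation problems. \emph{J. ACM} 45 (1998).

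\bibitem[B\'E85]{BE85} D.~Bakry and M.~\'Emery. Diffusions hypercontractives. In \emph{S\'eminaire de Probabilit\'es XIX}, Springer, 1985.

\bibitem[BCT10]{BCT10} B.~Benson, D.~Chakrabarty and P.~Tetali. $G$-parking functions, acyclic orientations and spanning trees. \emph{Discrete Math.} 310 (2010).

\bibitem[Bj\"o92]{Bjo92} A.~Bj\"orner. The homology and shellability of matroids and geometric lattices. In \emph{Matroid Applications}, Cambridge University Press, 1992.

\bibitem[Bor04]{Bor04} M.~Bordewich. Approximating the number of acyclic orientations for a class of sparse graphs. \emph{Combin. Probab. Comput.} 13 (2004).

\bibitem[BCDP06]{BCDP06} A.-S.~Boudou, P.~Caputo, P.~Dai Pra and G.~Posta. Spectral gap estimates for interacting particle systems via a Bochner-type identity. \emph{J. Funct. Anal.} 232 (2006).

\bibitem[BL76]{BL76} H.~J.~Brascamp and E.~H.~Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. \emph{J. Funct. Anal.} 22 (1976).

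\bibitem[BO92]{BO92} T.~Brylawski and J.~Oxley. The Tutte polynomial and its applications. In \emph{Matroid Applications}, Cambridge University Press, 1992.

\bibitem[CL26]{CL26} X.~Chen and K.~Liu. An FPRAS for counting common bases of two matroids. arXiv:2610.06724, 2026.

\bibitem[DFJ02]{DFJ02} M.~Dyer, A.~Frieze and M.~Jerrum. On counting independent sets in sparse graphs. \emph{SIAM J. Comput.} 31 (2002).

\bibitem[Gar73]{Gar73} H.~Garland. $p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups. \emph{Ann. of Math.} 97 (1973).

\bibitem[GZ83]{GZ83} C.~Greene and T.~Zaslavsky. On the interpretation of Whitney numbers through arrangements of hyperplanes, zonotopes, non-Radon partitions, and orientations of graphs. \emph{Trans. Amer. Math. Soc.} 280 (1983).

\bibitem[JVW90]{JVW90} F.~Jaeger, D.~L.~Vertigan and D.~J.~A.~Welsh. On the computational complexity of the Jones and Tutte polynomials. \emph{Math. Proc. Cambridge Philos. Soc.} 108 (1990).

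\bibitem[JVV86]{JVV86} M.~Jerrum, L.~Valiant and V.~Vazirani. Random generation of combinatorial structures from a uniform distribution. \emph{Theoret. Comput. Sci.} 43 (1986).

\bibitem[LLO25]{LLO25} J.~Leake, K.~Lindberg and S.~Oveis Gharan. Optimal trickle-down theorems for path complexes via $\mathcal C$-Lorentzian polynomials with applications to sampling and log-concave sequences. arXiv:2503.01005, 2025.

\bibitem[LP17]{LP17} D.~A.~Levin and Y.~Peres. \emph{Markov Chains and Mixing Times}, 2nd edition. American Mathematical Society, 2017.

\bibitem[NR21]{NR21} A.~Nathanson and D.~Ross. Tropical fans and normal complexes. arXiv:2110.08647, 2021.

\bibitem[Ope26]{OAI26} OpenAI. Approximate counting of common bases of two matroids. Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem[PY91]{PY91} C.~Papadimitriou and M.~Yannakakis. Optimization, approximation, and complexity classes. \emph{J. Comput. System Sci.} 43 (1991).

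\bibitem[SvH19]{SvH19} Y.~Shenfeld and R.~van Handel. Mixed volumes and the Bochner method. \emph{Proc. Amer. Math. Soc.} 147 (2019).

\bibitem[Sta73]{Sta73} R.~P.~Stanley. Acyclic orientations of graphs. \emph{Discrete Math.} 5 (1973).

\bibitem[Zas75]{Zas75} T.~Zaslavsky. Facing up to arrangements: face-count formulas for partitions of space by hyperplanes. \emph{Mem. Amer. Math. Soc.} 154 (1975).

\end{thebibliography}

\appendix

\section{Proof of Theorem~\ref{thm:tutte}}\label{app:tutte}

The Tutte polynomial of a matroid of rank $r$ on $n$ elements is
\[
T_M(x,y)=\sum_{S\subseteq[n]}(x-1)^{r-\rk S}(y-1)^{|S|-\rk S}.
\]
It has nonnegative coefficients and total degree at most $n$, and the dual matroid satisfies $T_{M^*}(x,y)=T_M(y,x)$ \cite{BO92}. Let $M^{(m)}$ be obtained by replacing every element with $m$ parallel copies, and let $M_{(k)}=((M^*)^{(k)})^*$. Independence oracles for $M^*$, $M^{(m)}$ and $M_{(k)}$ can be simulated with polynomially many calls to an oracle for $M$. Write $[k]_z=1+z+\dots+z^{k-1}$.

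\begin{theorem}[\cite{JVW90}]\label{thm:shift}
For $x,y\ge0$ and positive integers $k,m$,
\[
T_{M^{(m)}}(x,y)=[m]_y^{\,r}\;T_M\Bigl(1+\frac{x-1}{[m]_y},\,y^m\Bigr),\qquad
T_{M_{(k)}}(x,y)=[k]_x^{\,n-r}\;T_M\Bigl(x^k,\,1+\frac{y-1}{[k]_x}\Bigr).
\]
\end{theorem}

\THMtutte*
\begin{proof}
By duality it suffices to treat $T_M(x,y)$. If $y=0$, then $T_M(x,0)=\sum_kn_k(x-1)^{r-k}$ is a nonnegative combination of the $n_k$, and Theorem~\ref{thm:count} applies.

Let $0<y<1$ and $0<\eps<1$. Put $x_0=1+(x-1)(1-y)\ge1$ and $\eta=\eps(1-y)/(4n)$. Choose the least $k$ with $[k]_{x_0}\ge1/\eta$, and let $z=1-1/[k]_{x_0}$. Then choose the least $m$ with $z^m\le y$. We have $k\le\lceil1/\eta\rceil$ and $[k]_{x_0}\le1+x_0/\eta$, so both $k$ and $m$ are $O(n/\eps)$.

Let $M'=(M^{(m)})_{(k)}$. Applying both identities of Theorem~\ref{thm:shift}, and using $x_0^k-1=(x_0-1)/(1-z)$, we get
\[
T_{M'}(x_0,0)=[k]_{x_0}^{\,nm-r}\,[m]_z^{\,r}\;T_M(x',y'),\qquad y'=z^m,\quad x'=1+(x-1)\frac{1-y}{1-y'} .
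\]
The choice of $m$ gives $(1-\eta)y\le y'\le y$, and therefore $(1-\frac{\eta}{1-y})x\le x'\le x$. Since $T_M$ has nonnegative coefficients and total degree at most $n$,
\[
\Bigl(1-\frac\eps4\Bigr)T_M(x,y)\le\Bigl(1-\frac{\eps}{4n}\Bigr)^nT_M(x,y)\le T_M(x',y')\le T_M(x,y).
\]
The matroid $M'$ has polynomially many elements. By the case $y=0$, we can estimate $T_{M'}(x_0,0)$ within a factor $1\pm\eps/2$. Dividing by the explicit prefactor gives $T_M(x,y)$ within a factor $1\pm\eps$.
\end{proof}

\end{document}
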